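\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{indentfirst}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cer}{Cer}
\DeclareMathOperator{\Griff}{Griff}

\begin{document}

\title{Ceresa cycles and Jacobians of Fermat quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Ceresa cycle compares a curve with its negative inside its Jacobian. We study it for the cyclic quotients of the Fermat curve of degree $p^n$, where $p\geq 7$ is a prime. We prove that it has infinite order modulo algebraic equivalence unless the quotient is hyperelliptic. For $p\geq 13$ we also obtain a lower bound, quadratic in the degree, for the rank of the Griffiths group of the Jacobian of such a quotient.
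\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

In \cite{ceresa}, G. Ceresa proved that a very general curve of genus at least $3$ is not algebraically equivalent to its negative in its Jacobian. His argument does not apply to any given curve over a number field. The first such example was the Fermat quartic, treated by Harris \cite{harris} and Bloch \cite{bloch}. Since then, Fermat curves and their quotients have served as a test case for the conjectures of Beilinson and Bloch. For the quotients, the known results concern either individual curves or curves with extra symmetry. The purpose of this paper is to treat all the cyclic quotients whose degree is a power of a prime $p\geq 7$.

\subsection{Ceresa cycles and Fermat quotients}

Let $C$ be a smooth projective complex curve, embedded in its Jacobian $J$ by means of a base point. The \emph{Ceresa cycle}
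$$
\Cer(C)=[C]-(-1)_*[C]
$$
is homologically trivial. We denote by $\Griff(J)$ the group of homologically trivial $1$-cycles on $J$ modulo algebraic equivalence. The class of $\Cer(C)$ in $\Griff(J)$ does not depend on the base point, and is zero when $C$ is hyperelliptic.

A \emph{Fermat quotient} of degree $m$ is the smooth projective model of a curve
$$
w^m=t^a(1-t)^b,\qquad \gcd(a,b,m)=1.
$$
These are the cyclic covers of $\PP^1$ unramified outside $\{0,1,\infty\}$. Their Ceresa cycles can be torsion even when they are not hyperelliptic. Beauville and Schoen \cite{BS} found an example of degree $9$ which is torsion in $\Griff(J)$. Lilienfeldt and Shnidman \cite{LS} found another one of degree $12$, and an example of degree $15$ with torsion Abel--Jacobi image. No such example is known in prime degree, and this leads to the following problem.

\begin{question}
\label{question}
Let $C$ be a non-hyperelliptic Fermat quotient of prime degree. Does $\Cer(C)$ have infinite order modulo rational equivalence? Does it have infinite order modulo algebraic equivalence?
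\end{question}

Eskandari and Murty \cite{EM1} proved that the Ceresa cycle of a Fermat curve has infinite order modulo rational equivalence as soon as the degree has a prime factor greater than $7$. They raised the problem of the quotients in \cite{EM2}, in terms of the complex Abel--Jacobi map; see the discussion in \cite[\S3.3]{LS}. Nemoto \cite{nemoto} answered the first question for $p>7$ when the quotient carries an extra automorphism of order $3$. Algebraic equivalence has been studied one curve at a time, by Otsubo \cite{otsubo} for Fermat curves of degree at most $1000$, and by Kimura \cite{kimura} and Tadokoro \cite{tadokoro} for certain quotients.

There are two obstacles to going further with the existing methods. (1) The proofs in \cite{EM1} and \cite{nemoto} use an automorphism, which a general quotient does not have, to convert the cycle into a point of the Jacobian. Such a point gives no information on algebraic equivalence. (2) The recent criterion of Shnidman and Sweeting \cite{SS} requires a semistable fibre whose dual graph is not a tree. The Jacobians of Fermat quotients have complex multiplication, so there is no such fibre.

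We answer both parts of Question~\ref{question} in the affirmative, by means of cyclotomic units. Greenberg \cite{greenberg} showed that these units describe the Galois action on the $p$-torsion of the Jacobians of Fermat quotients of degree $p$. The work of Ihara, Anderson, Coleman and Ihara--Kaneko--Yukinari extends this description to Tate modules (see \cite{ihara90}). We go one step further down the fundamental group, where the Ceresa cycle appears by a theorem of Hain and Matsumoto \cite{HM}.

\subsection{Description of the results}
\label{results}

Throughout the paper $p\geq 7$ is a prime and $q=p^n$ with $n\geq 1$. We consider integers $a,b,c$ with $a+b+c=0$, none of them divisible by $q$, and not all divisible by $p$. We denote by $C$ the smooth projective curve over $\Q$ defined by
$$
w^q=t^a(1-t)^b,
$$
and by $J$ its Jacobian. The genus $g$ of $C$ is at least $3$. The curve $C$ has a rational point above $t=0$, which we take as base point. If two of $a,b,c$ are congruent modulo $q$, then $C$ is geometrically isomorphic to the hyperelliptic curve $w^q=t(1-t)$. Our main result, proved in Section~\ref{section_griffiths}, covers all the other cases.

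\begin{thm}
\label{main}
Assume that $a,b,c$ are pairwise distinct modulo $q$. Then $\Cer(C)$ has infinite order in $\Griff(J_{\mathbb{C}})$. Moreover, the cycles $\alpha_*\Cer(C)$, for $\alpha$ in the group ring $\Z[\mu_q]$, generate a subgroup of $\Griff(J_{\mathbb{C}})$ of rank at least
$$
\frac{q^2}{24}\left(1-\frac{1}{p}\right)\left(1-\frac{11}{p}\right).
$$
\end{thm}

Fermat quotients of prime degree at most $5$ have genus at most $2$, so this settles Question~\ref{question}. It has the following consequence.

\begin{cor}
\label{cor_main}
\begin{enumerate}
\item[(1)] Let $X$ be a curve of genus at least $2$ which is a Galois cover of $\PP^1$, branched over three points, whose group is a $p$-group with $p\geq 7$. Then $\Cer(X)$ is torsion modulo algebraic equivalence if and only if $X$ is hyperelliptic.
\item[(2)] Let $X$ be the Fermat quotient $w^m=t^a(1-t)^b$. Suppose that $a$, $b$, $-a-b$ are non-zero and pairwise distinct modulo some divisor $p^n$ of $m$ with $p\geq 7$. Then $\Cer(X)$ has infinite order modulo algebraic equivalence.
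\end{enumerate}
\end{cor}

Theorem~\ref{main} rests on a statement about the $p$-adic Abel--Jacobi map. Let $\zeta$ be a primitive $q$-th root of unity, and put $K=\Q(\zeta)$, $L=\Q_p(\zeta)$ and $H=T_pJ$. We write $G_K$ for the absolute Galois group of $K$. The action of $\mu_q$ on $C$ gives a decomposition into $G_K$-stable lines
$$
H\otimes_{\Z_p}L=\bigoplus_{i\in I}H_i,\qquad I=\{i\in\Z/q\Z \mid ia,\ ib,\ ic\neq 0\},
$$
where a fixed generator of $\mu_q$ acts on $H_i$ by $\zeta^i$. The Abel--Jacobi image of $\Cer(C)$ is a class
$$
\nu\in H^1\bigl(G_K,(\textstyle\bigwedge^3H)(-1)\bigr).
$$
We call a triple $(i,j,k)$ of units of $\Z/q\Z$ \emph{admissible} if $i+j+k=0$ and $i,j,k$ are pairwise distinct modulo $p$. For such a triple we put $V_{ijk}=(H_i\wedge H_j\wedge H_k)(-1)$, and we denote by $\nu_{ijk}$ the component of $\nu$ in $H^1(G_K,V_{ijk})$. The following result is proved in Section~\ref{section_AJ}.

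\begin{thm}
\label{thm_AJ}
Assume that $a,b,c$ are pairwise distinct modulo $q$. For every admissible triple $(i,j,k)$, the class $\nu_{ijk}$ is non-zero, and it remains so over every finite extension of $K$.
\end{thm}

All these classes are detected by a single Galois element $\rho$, which depends only on $p$. The values of the corresponding cocycles at $\rho$ are governed by one power series $T$ in four variables. The hyperelliptic quotients force $T$ to vanish on three subtori, and a direct computation gives its restriction to a fourth one. As a result, the leading coefficient of the relevant specialization of $T$ is a $p$-adic unit times
$$
(a-b)(b-c)(c-a)\cdot(i-j)(j-k)(k-i).
$$

\begin{rmq}
\begin{enumerate}
\item We need two eigenspaces of the $p$-part of the class group of $\Q(\mu_p)^+$ to vanish. This is clear when $p$ satisfies Vandiver's conjecture. It holds for every $p$, by \cite{kurihara} and by the theorem $K_8(\Z)=0$ of \cite{DEKM}, so our results are unconditional.
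\item The example of Beauville and Schoen shows that Theorem~\ref{main} fails for $p=3$. We do not treat the powers of $5$.
\item We make no claim about the complex Abel--Jacobi image of $\Cer(C)$. To deduce from Theorem~\ref{main} that it has infinite order, one would need the conjectural injectivity, up to torsion, of that map on cycles defined over $\Qbar$.
\end{enumerate}
\end{rmq}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cyclotomic units and a Galois commutator}
\label{section_commutator}

\subsection{Independence of two Soul\'e characters}

Let $\Gamma=\Gal(\Qbar/\Q(\mu_{p^\infty}))$. For odd $m\geq 3$, let $\kappa_m:\Gamma\to\Z_p$ be the $m$-th Soul\'e character \cite[\S6]{ihara90}. Its reduction modulo $p$ is the Kummer character attached to a $p$-th root of
$$
\eta_m=\prod_{r=1}^{p-1}(1-\zeta_p^r)^{r^{m-1}},
$$
where $\zeta_p$ is a primitive $p$-th root of unity.

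\begin{prop}
\label{soule}
There exist $\sigma,\tau\in\Gamma$ such that $\kappa_3(\sigma)\kappa_5(\tau)-\kappa_5(\sigma)\kappa_3(\tau)$ is a $p$-adic unit.
\end{prop}

\begin{proof}
Let $\omega$ be the Teichm\"uller character and let $A$ be the $p$-part of the class group of $\Q(\mu_p)$. For $m=3,5$, the group $K_{2m-2}(\Z)$ surjects onto the $\omega^{p-m}$-eigenspace of $A/pA$ (see \cite{kurihara} and \cite{soule}). This eigenspace is zero for $m=3$ by \cite{kurihara}, and for $m=5$ because $K_8(\Z)=0$ \cite{DEKM}.

For these two values, $p-m$ is even and $2\leq p-m\leq p-3$. Hence the $\omega^{p-m}$-eigenspace of $\Z[\zeta_p]^\times\otimes\Z_p$ is free of rank one. The cyclotomic units in it are generated by the $\omega^{p-m}$-component of $1-\zeta_p$, which equals $\eta_m^{-1}$ modulo $p$-th powers. By the theorem of Mazur and Wiles \cite[Theorem~15.7]{washington}, their index is the order of the same eigenspace of $A$, which is $1$. Thus $\eta_3$ and $\eta_5$ are not $p$-th powers in $\Q(\mu_p)$.

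Modulo $p$-th powers, $\eta_3$, $\eta_5$ and $\zeta_p$ lie in the eigenspaces of the distinct characters $\omega^{p-3}$, $\omega^{p-5}$ and $\omega$, so they are independent. The classes which become trivial in $\Q(\mu_{p^\infty})$ are the powers of $\zeta_p$. Therefore $(\kappa_3,\kappa_5):\Gamma\to\mathbb{F}_p^2$ is onto.
\end{proof}

We fix such a pair for the rest of the paper, and we put
$$
\rho=(\tau\sigma)^{-1}\sigma\tau.
$$

\subsection{The action of $\rho$ on the fundamental group}

Subgroups of pro-$p$ groups are understood to be closed. We write $[u,v]=uvu^{-1}v^{-1}$, and $N'$ for the commutator subgroup of $N$.

Let $F$ be the pro-$p$ fundamental group of $\PP^1_{\Qbar}\smallsetminus\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$. It is free on the standard loops $x$ and $y$ around $0$ and $1$, and $(xy)^{-1}$ is a loop around $\infty$. We use the following facts, for which we refer to \cite{ihara86}, \cite{IKY} and the survey \cite{ihara90}.

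\begin{itemize}
\item[(a)] Let $\gamma\in\Gamma$. Then $\gamma(x)=x$, and $\gamma(y)=f_\gamma yf_\gamma^{-1}$ for a unique $f_\gamma\in F'$. Moreover $\gamma(xy)$ is conjugate to $xy$.
\item[(b)] Under conjugation, $M=F'/F''$ is a free module of rank one over $\Lambda=\Z_p[[F/F']]=\Z_p[[x-1,y-1]]$, with basis $e=[x,y]$.
\item[(c)] An element $\gamma\in\Gamma$ acts on $M$ as multiplication by a unit $B_\gamma\in\Lambda^\times$. Putting $x=\exp X$ and $y=\exp Y$, one has
$$
\log B_\gamma=\pm\sum_{m\geq 3\text{ odd}}\frac{\kappa_m(\gamma)}{1-p^{m-1}}\cdot\frac{(X+Y)^m-X^m-Y^m}{m!}.
$$
The sign depends only on conventions and will play no role.
\end{itemize}

Since $\gamma(y)=[f_\gamma,y]\,y$, we have
\begin{equation}
\label{action_e}
\gamma(e)=\bigl(x[f_\gamma,y]x^{-1}\bigr)\,e\,[f_\gamma,y]^{-1}.
\end{equation}
If we write $h_\gamma e$ for the class of $f_\gamma$ in $M$, this gives
\begin{equation}
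\label{B_h}
B_\gamma=1+(x-1)(1-y)h_\gamma.
\end{equation}
The group $\Lambda^\times$ is abelian, so $B_\rho=1$, and \eqref{B_h} shows that $f_\rho\in F''$. In particular $\rho$ acts trivially on $F/F''$.

Every subgroup $N$ of $F$ is a free pro-$p$ group. Hence the commutator identifies $N'/[N',N]$ with the completed exterior square of $N/N'$ over $\Z_p$. We embed the latter in the completed tensor square by $u\wedge v\mapsto u\otimes v-v\otimes u$. For $N=F'$, the basis $e\otimes e$ thus gives an embedding
$$
F''/[F'',F']\hookrightarrow\Lambda_2=\Z_p[[x_1-1,\,y_1-1,\,x_2-1,\,y_2-1]].
$$
Conjugation by $x$ and by $y$ becomes multiplication by $x_1x_2$ and by $y_1y_2$.

\begin{lem}
\label{def_T}
The image of $f_\rho$ in $\Lambda_2$ is of the form $(x_1y_1x_2y_2-1)\,T$, with $T=T(x_1,y_1,x_2,y_2)\in\Lambda_2$. The image of $\rho(e)e^{-1}$ is
$$
(x_1x_2-1)(1-y_1y_2)(x_1y_1x_2y_2-1)\,T.
$$
\end{lem}

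\begin{proof}
Write $\rho(xy)=v(xy)v^{-1}$. Then
\begin{equation}
\label{at_infinity}
[v,xy]=x[f_\rho,y]x^{-1}\in F''.
\end{equation}
If $v\equiv x^r(xy)^s$ modulo $F'$, then $[v,xy]\equiv e^r$ modulo $[F',F]$, so that $r=0$. After multiplying $v$ on the right by a power of $xy$, we may therefore assume that $v\in F'$. Then $(1-xy)v=0$ in $M$, whence $v\in F''$.

We can now read \eqref{at_infinity} in $\Lambda_2$, where it becomes
$$
(1-x_1y_1x_2y_2)\,v=x_1x_2(1-y_1y_2)\,f_\rho.
$$
The element $1-x_1y_1x_2y_2$ is prime in $\Lambda_2$ and does not divide $1-y_1y_2$. This proves the first assertion. The second one follows from \eqref{action_e}, because $e$ commutes with $F''$ modulo $[F'',F']$.
\end{proof}

\subsection{The restriction of $T$ to $y_1=y_2=1$}

We put $\Delta(r,s,t)=(r-s)(s-t)(t-r)$. The computation below is a group-theoretic form of the formula for the Ihara bracket in depth two (compare \cite{ihara02}).

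\begin{prop}
\label{depth_two}
There is a unit $u\in\Z_p^\times$ such that, in $\Q_p[[S_1,S_2]]$ and with $S_3=-S_1-S_2$,
$$
T(\exp S_1,1,\exp S_2,1)=-u\,\Delta(S_1,S_2,S_3)+(\text{terms of degree}\geq 4).
$$
\end{prop}

\begin{proof}
Let $R$ be the normal subgroup of $F$ generated by $y$. It contains $F'$. The group $R/R'$ is free of rank one over $\Z_p[[x-1]]$, with basis $y$, and $\Gamma$ acts trivially on it. The map $M\to R/R'$ sends $h(x,y)e$ to $(x-1)h(x,1)y$. As above, we embed $R'/[R',R]$ in $\Z_p[[x_1-1,x_2-1]]$. By functoriality of exterior squares, the image of $f_\rho$ in this ring is
\begin{equation}
\label{first_way}
(x_1-1)(x_2-1)(x_1x_2-1)\,T(x_1,1,x_2,1).
\end{equation}
We compute this image in a second way.

For $\gamma\in\Gamma$, let $\varphi_\gamma(x)y$ be the class of $f_\gamma$ in $R/R'$. By \eqref{B_h} we have $B_\gamma(x,1)=1$ and $\varphi_\gamma(x)=-\frac{\partial B_\gamma}{\partial y}(x,1)$. Hence (c) gives
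\begin{equation}
\label{phi}
\varphi_\gamma(\exp X)=\mp\sum_{m\geq 3\text{ odd}}\frac{\kappa_m(\gamma)}{1-p^{m-1}}\cdot\frac{X^{m-1}}{(m-1)!}.
\end{equation}
The map $r\mapsto\gamma(r)r^{-1}$ induces a continuous homomorphism $D_\gamma:R/R'\to R'/[R',R]$. It commutes with conjugation by $x$, and it sends $y$ to $[f_\gamma,y]$. Therefore
$$
D_\gamma(h(x)y)=h(x_1x_2)\bigl(\varphi_\gamma(x_1)-\varphi_\gamma(x_2)\bigr).
$$

The uniqueness in (a) yields $f_{\gamma\gamma'}=\gamma(f_{\gamma'})f_\gamma$. Applied to the equality $\sigma\tau=\tau\sigma\rho$, this gives
$$
\tau\sigma(f_\rho)=\sigma(f_\tau)\,f_\sigma\,f_\tau^{-1}\,\tau(f_\sigma)^{-1}.
$$
The group $\Gamma$ acts trivially on $R'/[R',R]$. So, writing $\varphi=\varphi_\sigma$ and $\psi=\varphi_\tau$, we find in this quotient
\begin{align*}
f_\rho&=D_\sigma(f_\tau)-D_\tau(f_\sigma)+[f_\tau,f_\sigma]\\
&=\psi(x_1x_2)\bigl(\varphi(x_1)-\varphi(x_2)\bigr)-\varphi(x_1x_2)\bigl(\psi(x_1)-\psi(x_2)\bigr)\\
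&\qquad+\psi(x_1)\varphi(x_2)-\varphi(x_1)\psi(x_2)\\
&=-\det\begin{pmatrix}1&1&1\\ \varphi(x_1)&\varphi(x_2)&\varphi(x_1x_2)\\ \psi(x_1)&\psi(x_2)&\psi(x_1x_2)\end{pmatrix}.
\end{align*}
Now put $x_1=\exp S_1$ and $x_2=\exp S_2$. By \eqref{phi}, the determinant has no term of degree less than $6$, and its term of degree $6$ is
$$
u\,(S_2^2-S_1^2)(S_3^2-S_1^2)(S_3^2-S_2^2)=-u\,S_1S_2S_3\,\Delta(S_1,S_2,S_3),
$$
where
$$
u=\frac{\kappa_3(\sigma)\kappa_5(\tau)-\kappa_5(\sigma)\kappa_3(\tau)}{48\,(1-p^2)(1-p^4)}.
$$
This is a unit by Proposition~\ref{soule}. The product $(x_1-1)(x_2-1)(x_1x_2-1)$ has leading term $-S_1S_2S_3$, so comparison with \eqref{first_way} completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Fermat quotients and non-trivial Abel--Jacobi classes}
\label{section_AJ}

We first express the action of $\rho$ on the fundamental group of $C$ in terms of $T$. We apply this to the hyperelliptic quotients in order to find zeros of $T$, and then to the other quotients in order to prove Theorem~\ref{thm_AJ}.

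\subsection{The Johnson homomorphism of a Fermat quotient}

Let $C$ be as in Subsection~\ref{results}; here it is allowed to be hyperelliptic. Let $\theta:F\to\Z/q\Z$ be the homomorphism with $\theta(x)=a$ and $\theta(y)=b$, and let $N$ be its kernel. Then $N$ is the pro-$p$ fundamental group of the part of $C_{\Qbar}$ which lies over $\PP^1\smallsetminus\{0,1,\infty\}$. Its quotient by the inertia subgroups is the pro-$p$ fundamental group $\Pi$ of $C_{\Qbar}$, and $\Pi/\Pi'=H$.

The Puiseux series $w=t^{a/q}(1-t)^{b/q}$ has rational coefficients. It defines a Galois-invariant lift of $\overrightarrow{01}$, which specializes to a rational point of $C$ above $t=0$. With this base point, the surjection $N\to\Pi$ is Galois equivariant.

Conjugation by $F$ induces on $H$ the action of the covering group. We choose the generator of $\mu_q$ so that $v\in F$ acts on $H_i$ by $\zeta^{i\theta(v)}$. The group $F$ acts trivially on $N/F'$, and $0\notin I$, so the image of $M$ spans $H\otimes L$. The image of $e$ is therefore $\sum_{i\in I}e_i$, where each $e_i$ is a basis of $H_i$. The map $M\to H\otimes L$ is given by
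\begin{equation}
\label{M_to_H}
h(x,y)e\longmapsto\sum_{i\in I}h(\zeta^{ia},\zeta^{ib})\,e_i.
\end{equation}
In particular $\rho$ acts trivially on $H$.

We have $\Pi'/[\Pi',\Pi]=(\bigwedge^2H)/\Z_p\Omega$, where the symplectic class $\Omega$ is a linear combination of the $e_i\wedge e_{-i}$. If an automorphism $\alpha$ of $\Pi$ is trivial on $H$, its \emph{Johnson homomorphism} is
$$
\delta(\alpha):H\longrightarrow(\textstyle\bigwedge^2H)/\Z_p\Omega,\qquad h\longmapsto\alpha(h)h^{-1}.
$$
It is additive in $\alpha$. Let $i\neq j$ be elements of $I$ such that $i+j\in I$. We denote by $\delta_{ij}(\alpha)\in L$ the coefficient of $e_i\wedge e_j$ in $\delta(\alpha)(e_{i+j})$, which is well defined because $i+j\neq 0$. If $\alpha$ is conjugation by $v\in\Pi$, then $\delta(\alpha)(h)=v\wedge h$. Since $i+j\notin\{i,j\}$, it follows that $\delta_{ij}$ vanishes on inner automorphisms.

\begin{lem}
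\label{johnson}
We have $\delta_{ij}(\rho)=0$ if and only if $T(\zeta^{ia},\zeta^{ib},\zeta^{ja},\zeta^{jb})=0$.
\end{lem}

\begin{proof}
For $v\in F$ we have $\rho(v)\in F''v$, and the subgroup $F''\subseteq N'$ has central image in $N/[N',N]$. So the action of $\rho$ on $N/[N',N]$ commutes with conjugation by $F$. Consequently $\delta(\rho)$ respects eigenspaces, and $\delta_{ij}(\rho)$ is also the coefficient of $e_i\wedge e_j$ in $\delta(\rho)(e)$, the class of $\rho(e)e^{-1}$. By Lemma~\ref{def_T} and \eqref{M_to_H}, this coefficient is
$$
(\zeta^{(i+j)a}-1)(1-\zeta^{(i+j)b})(\zeta^{-(i+j)c}-1)\,T(\zeta^{ia},\zeta^{ib},\zeta^{ja},\zeta^{jb}).
$$
The first three factors are non-zero because $i+j\in I$.
\end{proof}

\subsection{Zeros and leading term of $T$}

The next lemma uses the familiar effect of a hyperelliptic involution on Johnson homomorphisms (compare \cite{BLLS}).

\begin{lem}
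\label{zeros}
If $(a,b)$ is one of $(1,1)$, $(1,-2)$, $(-2,1)$, then
$$
T(s_1^a,s_1^b,s_2^a,s_2^b)=0\qquad\text{in }\Z_p[[s_1-1,s_2-1]].
$$
\end{lem}

\begin{proof}
For every power $q$ of $p$, the corresponding curve $C$ is hyperelliptic, and $I$ consists of all non-zero classes. The hyperelliptic involution is defined over $\Q$. It is therefore represented by an automorphism $\iota$ of $\Pi$ which acts by $-1$ on $H$ and commutes with $\rho$ up to an inner automorphism. Since $\delta(\iota\rho\iota^{-1})=-\delta(\rho)$, all the $\delta_{ij}(\rho)$ vanish.

By Lemma~\ref{johnson}, the series in the statement vanishes at every pair $(s_1,s_2)$ of non-trivial $p$-power roots of unity with $s_1\neq s_2^{\pm1}$. By the Weierstrass preparation theorem, a non-zero power series in one variable over the integers of a $p$-adic field has finitely many zeros in the open unit disc. We conclude by applying this to each variable in turn.
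\end{proof}

\begin{prop}
\label{nonvanishing}
Assume that $a,b,c$ are pairwise distinct modulo $q$, and let $(i,j,k)$ be admissible. Then $T(\zeta^{ia},\zeta^{ib},\zeta^{ja},\zeta^{jb})\neq 0$.
\end{prop}

\begin{proof}
We first treat $a,b,i,j$ as indeterminates, with $c=-a-b$ and $k=-i-j$, and we expand
$$
T\bigl(\exp(iaS),\exp(ibS),\exp(jaS),\exp(jbS)\bigr)=\sum_{r\geq 0}P_r(a,b;i,j)\,S^r.
$$
The polynomial $P_r$ has coefficients in $\Q_p$ and is homogeneous of degree $r$ in $(a,b)$. By Lemma~\ref{zeros}, it is divisible by $\Delta(a,b,c)$. Hence $P_0=P_1=P_2=0$, and $P_3=\Delta(a,b,c)Q(i,j)$ for some polynomial $Q$. We find $Q$ by taking $(a,b)=(1,0)$. Since $\Delta(1,0,-1)=-2$, Proposition~\ref{depth_two} gives
\begin{equation}
\label{P3}
P_3=\frac{u}{2}\,\Delta(a,b,c)\,\Delta(i,j,k).
\end{equation}

We now give $a,b$ their values, and we lift $i,j$ to integers. The series
$$
U(s)=T(s^{ia},s^{ib},s^{ja},s^{jb})\in\Z_p[[s-1]]
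$$
is equal to $P_3\,(s-1)^3$ plus terms of higher order.

At most one of the differences $a-b$, $b-c$, $c-a$ is divisible by $p$. Indeed, otherwise $a\equiv b\equiv c$ and $3a\equiv 0$ modulo $p$, which is excluded. Let $d$ be the difference divisible by $p$ if there is one, and any of the three differences if there is none. By \eqref{P3}, $P_3/d$ is a $p$-adic unit.

Modulo $s^d-1$, two of $s^a,s^b,s^c$ coincide, and the third is the inverse square of their common value. Lemma~\ref{zeros} thus shows that $s^d-1$ divides $U(s)$ in $\Z_p[[s-1]]$. The quotient has leading term $(P_3/d)(s-1)^2$, so
$$
U(s)=(s^d-1)(s-1)^2\,U_0(s)\qquad\text{with }U_0\in\Z_p[[s-1]]^\times.
$$
As $q$ does not divide $d$, we obtain $U(\zeta)\neq 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_AJ}}

The Weil pairing defines a map
\begin{align*}
(\textstyle\bigwedge^3H)(-1)&\longrightarrow\mathrm{Hom}\bigl(H,(\textstyle\bigwedge^2H)/\Z_p\Omega\bigr)\\
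h_1\wedge h_2\wedge h_3&\longmapsto\bigl(h\mapsto\langle h_1,h\rangle\,h_2\wedge h_3+\langle h_2,h\rangle\,h_3\wedge h_1+\langle h_3,h\rangle\,h_1\wedge h_2\bigr).
\end{align*}
If $\gamma\in\Gamma$ acts trivially on $H$, then all cocycles representing $\nu$ take the same value $\nu(\gamma)$ at $\gamma$. Hain and Matsumoto \cite[Theorem~3]{HM} identify $\nu$, for a pointed curve of genus at least $3$, with the Johnson class of the Galois action on $\Pi$. We use their theorem in the following form: the map above sends $\nu(\gamma)$ to a non-zero rational multiple of $\delta(\gamma)$.

We apply this to $\gamma=\rho$ and to an admissible triple $(i,j,k)$. The only basis vector which pairs non-trivially with $e_{i+j}$ is $e_k$. So the coefficient of $e_i\wedge e_j\wedge e_k$ in $\nu(\rho)$ is a non-zero multiple of $\delta_{ij}(\rho)$. It is non-zero by Lemma~\ref{johnson} and Proposition~\ref{nonvanishing}.

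If $K'/K$ is finite, then $\rho^r\in G_{K'}$ for some $r\geq 1$. This element acts trivially on $V_{ijk}$, so every coboundary vanishes at it. On the other hand $\nu_{ijk}(\rho^r)=r\,\nu_{ijk}(\rho)\neq 0$. Hence $\nu_{ijk}$ is non-zero in $H^1(G_{K'},V_{ijk})$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Jacobi sums and cycles of infinite order}
\label{section_griffiths}

In this section $a,b,c$ are pairwise distinct modulo $q$. Following the method of Bloch \cite{bloch}, we look for components of the Abel--Jacobi map which vanish on all algebraically trivial cycles.

\subsection{Algebraically trivial cycles}

For a unit $i$ of $\Z/q\Z$, we put
$$
\varepsilon(i)=2\left(\left\{\frac{ia}{q}\right\}+\left\{\frac{ib}{q}\right\}+\left\{\frac{ic}{q}\right\}\right)-3\in\{\pm1\},
$$
where braces denote fractional parts. The function $\varepsilon$ is odd. We call an admissible triple \emph{good} if $\varepsilon(i)=\varepsilon(j)=\varepsilon(k)$.

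\begin{lem}
\label{coniveau}
Let $(i,j,k)$ be good.
\begin{enumerate}
\item[(1)] If $B$ is an abelian variety over a finite extension $K'$ of $K$, then every $G_{K'}$-equivariant $\Z_p$-linear map $T_pB\to V_{ijk}$ is zero.
\item[(2)] Let $Z$ be a $1$-cycle on $J_K$ which is algebraically trivial over $\mathbb{C}$. Then the $V_{ijk}$-component of its Abel--Jacobi class vanishes over a finite extension of $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a prime $\ell\equiv 1\pmod q$ above which $J$ and $B$ have good reduction. An arithmetic Frobenius element of $G_K$ above $\ell$ acts on $H_i$ by the Jacobi sum
$$
\pi_i=-\sum_{t\in\mathbb{F}_\ell\smallsetminus\{0,1\}}\chi^{ia}(t)\chi^{ib}(1-t)\in\Z[\zeta],
$$
where $\chi$ is a character of order $q$ of $\mathbb{F}_\ell^\times$ which does not depend on $i$. By Stickelberger's theorem, there is a prime $\mathfrak{l}$ of $\Z[\zeta]$ above $\ell$ at which $\pi_i$ has valuation $(1+\varepsilon(i))/2$ for every unit $i$ (see \cite{weil} for both facts).

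Since the triple is good, $\pi_i\pi_j\pi_k$ is a unit either at $\mathfrak{l}$ or at its complex conjugate. Frobenius acts on $V_{ijk}$ by $\pi_i\pi_j\pi_k/\ell$, and no positive power of this number is an algebraic integer. The eigenvalues of an arithmetic Frobenius on $T_pB$ are algebraic integers, and the assertion follows.

(2) By specialization, $Z$ is algebraically trivial over $\Qbar$. So, over some number field $K'\supseteq K$, it is rationally equivalent to a sum of images, under correspondences, of divisors of degree zero on smooth projective curves. Let $B$ be the product of the Jacobians of these curves. The Abel--Jacobi map commutes with correspondences. Hence the class of $Z$ comes from $H^1(G_{K'},T_pB)$ through an equivariant map $T_pB\to(\bigwedge^3H)(-1)$, and (1) applies.
\end{proof}

\subsection{Counting good triples}

\begin{prop}
\label{count}
Let $r=q/p$. The number $n_0$ of good ordered triples is positive, and it is at least $r^2(p-1)(p-11)/4$.
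\end{prop}

\begin{proof}
A pair of units $(i,j)$ extends to an admissible triple exactly when $j/i$ is not congruent modulo $p$ to one of the four distinct classes $1$, $-1$, $-2$, $-1/2$. So there are $r^2(p-1)(p-5)$ admissible triples. Among them, the good ones have characteristic function
$$
\tfrac14\bigl(1+\varepsilon(i)\varepsilon(j)+\varepsilon(j)\varepsilon(k)+\varepsilon(k)\varepsilon(i)\bigr).
$$
For $v\in\mathbb{F}_p^\times$, let $E(v)$ be the mean of $\varepsilon$ over the $r$ lifts of $v$ to $\Z/q\Z$. The function $E$ is odd. The sum of $\varepsilon(i)\varepsilon(j)$ over all pairs of units is zero, and the contributions of the ratios $1$ and $-1$ cancel. Its sum over admissible triples is therefore $-2r^2\sum_vE(v)E(-2v)$. By symmetry we obtain
\begin{equation}
\label{n0}
n_0=\frac{r^2}{4}\Bigl((p-1)(p-5)-6\sum_{v\in\mathbb{F}_p^\times}E(v)E(-2v)\Bigr).
\end{equation}
Since $|E|\leq 1$, this gives the lower bound. It remains to prove that $n_0>0$ for $p=7$ and $p=11$.

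We claim that $|E(v)|<1$ for all $v$ when $q>p$. Put $\beta(t)=\{t\}-1/2$, and write $a=p^sa'$ with $a'$ prime to $p$, so that $p^s\leq r$. The distribution relation for $\beta$ gives
$$
\sum_{i\equiv v\ (\mathrm{mod}\ p)}\beta(ia/q)=p^s\,\beta(va'/p),
$$
and similarly for $b$ and $c$. If $p\nmid abc$, it follows that $rE(v)=\pm1$. If for instance $p\mid a$, then $b\equiv-c\not\equiv 0\pmod p$. The contributions of $b$ and $c$ then cancel, and $r|E(v)|=2p^s|\beta(va'/p)|<r$. This proves the claim.

Let $p=11$. By \eqref{n0} it suffices to find $v$ with $E(v)E(-2v)<1$. If $q>11$, this follows from the claim. If $q=11$, then up to order and multiplication by a unit we have $(a,b,c)\equiv(1,2,8)$. For this triple $\varepsilon(1)=\varepsilon(2)=-1$, so $v=1$ works.

Let $p=7$. Then \eqref{n0} reads
$$
n_0=\frac{3r^2}{2}\Bigl(\prod_{v=1,2,4}\bigl(1+E(v)\bigr)+\prod_{v=1,2,4}\bigl(1-E(v)\bigr)\Bigr).
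$$
If $q>7$, this is positive by the claim. If $q=7$, then up to order and multiplication by a unit we have $(a,b,c)\equiv(1,2,4)$. Hence $E(1)=E(2)=E(4)=\pm1$, and $n_0=12$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor_main}}

Let $\mathcal{G}$ be the set of good unordered triples. It has $n_0/6$ elements, and it is non-empty by Proposition~\ref{count}. If a non-zero multiple of $\Cer(C)$ were algebraically trivial, then by Lemma~\ref{coniveau} the classes $\nu_{ijk}$, for $\{i,j,k\}\in\mathcal{G}$, would vanish over a finite extension of $K$. This contradicts Theorem~\ref{thm_AJ}, and proves the first assertion of Theorem~\ref{main}.

An element $\alpha\in\Z[\mu_q]$ acts on $H_i$ by a scalar $\alpha_i$, and the $V_{ijk}$-component of the class of $\alpha_*\Cer(C)$ is $\alpha_i\alpha_j\alpha_k\,\nu_{ijk}$. The $\alpha_i$ are independent linear forms on $L[\mu_q]$, in which $\Z[\mu_q]$ is Zariski dense. Distinct monomials are linearly independent, so the vectors $(\alpha_i\alpha_j\alpha_k)_{\{i,j,k\}\in\mathcal{G}}$ span $L^{\mathcal{G}}$. Choose $n_0/6$ elements $\alpha$ whose vectors form a basis, and suppose that an integral combination $\sum m_\alpha\,\alpha_*\Cer(C)$ is algebraically trivial. Lemma~\ref{coniveau} and Theorem~\ref{thm_AJ} give $\sum m_\alpha\,\alpha_i\alpha_j\alpha_k=0$ for every triple in $\mathcal{G}$. Hence all the $m_\alpha$ are zero, and the rank is at least $n_0/6$. In view of Proposition~\ref{count}, this completes the proof of Theorem~\ref{main}.

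We turn to Corollary~\ref{cor_main}. If $f:X\to C$ is a non-constant morphism of curves, then the induced map of Jacobians sends $\Cer(X)$ to $\deg(f)\Cer(C)$, for compatible base points. So $\Cer(X)$ has infinite order modulo algebraic equivalence whenever $\Cer(C)$ does. This proves (2).

In (1), suppose first that the group is cyclic. Since $X$ has positive genus, it is one of the curves of Subsection~\ref{results}. It is then either hyperelliptic or covered by Theorem~\ref{main}. Suppose now that the group is not cyclic. It is generated by two elements, so its Frattini quotient is $(\Z/p\Z)^2$. Hence $X$ covers every Fermat quotient of degree $p$, in particular the one with $(a,b,c)=(1,2,-3)$, to which Theorem~\ref{main} applies. Finally, the Ceresa cycle of a hyperelliptic curve is algebraically trivial, which gives the converse. \qed

\begin{rmq}
Let $W_d\subseteq J$ be the image of the $d$-th symmetric power of $C$. The cycles $W_d-(-1)_*W_d$ considered in \cite{ceresa}, \cite{otsubo} and \cite{nemoto} also have infinite order modulo algebraic equivalence, for $1\leq d\leq g-2$. Indeed, $d!\,W_d$ is the $d$-th Pontryagin power of $[C]$, so the Abel--Jacobi class of this cycle is a non-zero multiple of $\Omega^{d-1}\wedge\nu$. In this range, multiplication by $\Omega^{d-1}$ is injective on $\bigwedge^3H\otimes L$. It has an equivariant left inverse, because $G_K$ acts diagonally. One concludes as above from Theorem~\ref{thm_AJ} and Lemma~\ref{coniveau}~(1).
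\end{rmq}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
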